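# Quenched invariance principles for random walks on the exclusion process and in Markovian environments with a spectral gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a law of large numbers and a quenched invariance principle for every elliptic finite-range random walk driven by the symmetric simple exclusion process on $\mathbb Z^d$, $d\ge3$, at every density and every exclusion rate. We prove the same in every dimension for Markovian environments with an $L^2$ spectral gap and finite speed of propagation. No smallness, drift, monotonicity or uniform mixing is assumed. In both cases the environment seen from the walker converges in total variation to an invariant measure equivalent to equilibrium.

## 1. Introduction

### 1.1 Model and results

Let $(\eta_t)_{t\ge0}$ be a Markov process on $\mathbb S^{\mathbb Z^d}$, with $\mathbb S$ Polish, in discrete or continuous time. Assume that its kernels $P_t$ commute with the shifts $\theta_x\eta=\eta(x+\cdot)$. Let $\mu$ be a shift-invariant stationary law.

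Given the environment $\omega=(\eta_t)_{t\geq0}$, the walk starts at $X_0=0$. At each integer time $t$ it makes the step $\xi_t=X_{t+1}-X_t=e$ with probability $p_e(\theta_{X_t}\eta_t)$. We assume throughout that the steps are bounded, that $p_e(\eta)$ depends only on the restriction of $\eta$ to a finite set $\Lambda$, and that the walk is elliptic:

**(E)** There are $\kappa>0$ and a set $\mathcal R\subset\mathbb Z^d$, not contained in an affine hyperplane, such that $p_e\ge\kappa$ for all $e\in\mathcal R$.

The environment seen from the walker, $\bar\eta_t=\theta_{X_t}\eta_t$, is a Markov chain with kernel
$$Qf(\eta)=\sum_e p_e(\eta)\,P_1f(\theta_e\eta).$$
With $\eta_0\sim\mu$, we consider three conclusions.

- **(i)** $Q$ has an invariant probability $\nu$ equivalent to $\mu$, and $\|\mu Q^n-\nu\|_{TV}\to0$.
- **(ii)** $X_n/n\to v:=\sum_e e\,\nu(p_e)$ almost surely.
- **(iii)** For almost every $\omega$, the law of $\big((X_{\lfloor nt\rfloor}-ntv)/\sqrt n\big)_{t\ge0}$ given $\omega$ converges to that of a Brownian motion with a deterministic, positive definite covariance $\Sigma$.

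**Theorem 1.** Let $d\ge3$. Let $\eta$ be the symmetric simple exclusion process in which each edge swaps its endpoints at rate $\gamma>0$, and let $\mu$ be the Bernoulli product measure of density $\rho\in(0,1)$. Then (i)–(iii) hold, and $\|\mu Q^n-\nu\|_{TV}\le Cn^{-c}$ for some $c>0$.

**Theorem 2.** Let $d\ge1$ and suppose that, for some $\lambda>0$ and all $f$,
$$\|P_nf-\mu(f)\|_{L^2(\mu)}\le Ce^{-\lambda n}\|f\|_{L^2(\mu)}.\tag{G}$$
Then (i) and (ii) hold, $d\nu/d\mu\in L^2(\mu)$, and
$$\|Q^nf-\nu(f)\|_{L^2(\mu)}\le Ce^{-cn}\|f\|_{L^2(\mu)}.\tag{1.1}$$
Moreover, (iii) holds under the following additional condition.

**(D)** There is $A\geq 1$ such that, for every $p$, $\mathbb E|\mathrm{Cov}(F,G\mid\eta_0)|\le C_pn^{-p}$ whenever $|F|,|G|\le1$ are functions of the environment at times $0,\dots,n$ in two boxes of side at most $n$ at distance at least $n^A$.

Condition (D) holds for every finite-range particle system with bounded rates, by finite speed of propagation. Some spatial condition is necessary, since (iii) can fail for spatially constant environments.

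Theorem 2 covers the East model, the other kinetically constrained models with a gap [CMRT], and finite-range Glauber dynamics with a gap. It also covers independent site chains with a gap. In particular, it applies to the model of Bandyopadhyay and Zeitouni [BZ] in every dimension, without their condition (A3).

### 1.2 Previous results

For independent site chains, Boldrighini, Minlos and Pellegrinotti [BMP] proved a perturbative quenched central limit theorem (CLT) for $d\ge3$. Bandyopadhyay and Zeitouni [BZ] proved an annealed invariance principle under a trade-off between mixing and disorder, and a quenched one for $d>7$ under a stronger trade-off. They asked whether these restrictions are needed. For environments that mix *uniformly* in the initial configuration, quenched CLTs in all dimensions were obtained in [DKL] and, non-perturbatively, in [DoL]; see also [RV].

Under a spectral gap without uniform mixing, the results of [KO, ABF] are perturbative. Blondel, Hilário and Teixeira [BHT] proved a non-perturbative law of large numbers for nearest-neighbour walks in $d=1$, extended to finite range in [Al]. They left fluctuations and higher dimensions open. The annealed CLT of [ABBT] holds in all dimensions but requires an exact renewal structure.

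The exclusion process has no gap, and its correlations decay like $t^{-d/2}$. In $d=1$, strong drift and extreme exclusion rates were treated in [ASV, HS]. Using monotonicity, [HKT, CKR] obtained the law of large numbers for the standard nearest-neighbour model at all densities but at most one, with an annealed CLT at nonzero speed; see also [CP]. In $d\ge2$, I know of no previous law of large numbers for a general walk on the exclusion process.

The closest result concerns a Poisson field of independent particles. There Bethuelsen and Völlering [BV] proved a law of large numbers for $d\ge5$ and an annealed invariance principle for $d\ge9$.

Theorem 1 is quenched, and it covers every dimension in which $t^{-d/2}$ is integrable at infinity. We claim nothing for exclusion in $d\le2$.

### 1.3 Method

For Theorem 2, we use that the walker has only polynomially many possible positions at time $n$. This turns (G) into a Doeblin–Fortet inequality for $Q$, however strong the interaction.

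For Theorem 1, we regard the walker as an observer making adaptive queries. Its conditional law for the environment stays *strongly Rayleigh*. We show that the distance of such a measure from $\mu$ is controlled by its means and covariances. These evolve by heat equations driven by martingale noise, and they stay bounded in norm when $d\ge3$. A related use of the strong Rayleigh property, for cutoff on tori, appears in [Ch].

We borrow forced steps from [CZ, BZ], and the use of two walks in one environment from [BS].

**Notation.** $\mathbb P^\pi$ is the joint law of the environment and the walks when $\eta_0\sim\pi$, and $E^\omega$ is expectation given $\omega$. A prime refers to a second walk, conditionally independent of the first given $\omega$. Put
$$S_{t,n}=X_{t+n}-X_t-nv,\qquad S_n=S_{0,n},\qquad Y_t=X_t-X'_t.$$
Constants $c,C>0$ depend only on the model and may change from line to line.

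## 2. Reduction to two walks

We use the following theorem [MW, DeL, RS]. Let a stationary ergodic Markov chain have kernel $\Pi$. Let $g$ be bounded, centred and $\mathbb R^d$-valued, with $\|\sum_{k<n}\Pi^kg\|_{L^2}=O(n^\alpha)$ for some $\alpha<1/2$. Then, from almost every starting point, the partial sums of $g$ satisfy the invariance principle, with covariance equal to their stationary asymptotic covariance.

**Lemma 3.** Suppose that $P_nf\to\mu(f)$ in $L^2(\mu)$ for every $f\in L^2(\mu)$, and that $\nu\ll\mu$ is $Q$-invariant. Then $\nu$ is equivalent to $\mu$ and (ii) holds. If also
$$\mathbb E^\nu[S_n\cdot S_n']\le Cn^{1-c}\quad\text{for all powers of two } n,\tag{2.1}$$
then the convergence in (iii) holds, with $\Sigma=\lim_n n^{-1}\mathbb E^\nu[S_n\otimes S_n]$.

*Proof.* Fix $e\in\mathcal R$. If $\nu(B)=0$, then
$$0=\nu Q^n(B)\ge\kappa^n\int (P_n1_B)\circ\theta_{ne}\,d\nu .$$
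The integral tends to $\mu(B)$, so $\mu(B)=0$.

The map $T:(\eta_t)\mapsto(\theta_e\eta_{t+1})$ preserves the equilibrium law of the environment. It is mixing, by the Markov property and the hypothesis on $P_n$. Under $\mathbb P^\nu$, the sequence $\omega_n=(\theta_{X_n}\eta_{n+t})_{t\ge0}$ is a stationary Markov chain whose marginal is equivalent to that equilibrium law.

We now use Kozlov's argument. By (E), an invariant set $B$ of this chain satisfies $1_B\le1_B\circ T$ almost surely, so it is trivial. Thus $(\omega_n)$ is ergodic, and so is $(\omega_n,\xi_n)$. The ergodic theorem gives (ii).

The left side of (2.1) equals $\|E^\omega S_n\|_{L^2}^2$, and $\|E^\omega S_n\|_{L^2}$ is subadditive in $n$. So (2.1) extends to all $n$. Apply the quoted theorem to $(\omega_n,\xi_n)$ and $g=\xi-v$. ∎

The hypothesis on $P_n$ holds under (G). It also holds for symmetric exclusion, where $\mu$ is reversible and ergodic.

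## 3. Proof of Theorem 2

In this section $\|\cdot\|_p$ is the $L^p(\mu)$ norm, and adjoints are taken in $L^2(\mu)$.

### 3.1 The walker inherits the gap

The environment evolves autonomously and $|X_n|\le Cn$. Hence, for $f\ge0$,
$$Q^nf\le\sum_{|x|\le Cn}(P_nf)\circ\theta_x .$$
Taking adjoints and using (G), we get
$$\|Q^{*n}f\|_2\le Cn^d\big(\|f\|_1+e^{-\lambda n}\|f\|_2\big).$$
Choose $n_0$ for which the coefficient of $\|f\|_2$ is at most $1/2$, and iterate. Since $Q^*$ is a contraction of $L^1$, there is $K$ such that
$$\|Q^{*n}f\|_2\le K\|f\|_1+Ke^{-cn}\|f\|_2\qquad(n\ge0).\tag{3.1}$$

Fix $e\in\mathcal R$ and let $Tf=(P_1f)\circ\theta_e$. The operator $Q^{*R}-\kappa^RT^{*R}$ is positive and multiplies integrals by $1-\kappa^R$. So, if $\mu(f)=0$,
$$\|Q^{*R}f\|_1\le(1-\kappa^R)\|f\|_1+C\kappa^Re^{-\lambda R}\|f\|_2 .$$
Fix $R$ with $CKe^{-\lambda R}\le1/2$. Applying the last bound to $Q^{*n}f$ and using (3.1) gives
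$$\|Q^{*(R+n)}f\|_1\le(1-\kappa^R/2)\|f\|_1+e^{-cn}\|f\|_2 .$$
Together with (3.1), this shows that for large $n$ the operator $Q^{*(R+n)}$ is a strict contraction on mean-zero functions, in the norm $\|f\|_1+\frac{\kappa^R}{4K}\|f\|_2$.

This norm is equivalent to $\|\cdot\|_2$. Therefore $Q^{*n}1$ converges in $L^2$ to an invariant density $h$, and
$$\|Q^{*n}f-\mu(f)h\|_2\le Ce^{-cn}\|f\|_2.$$
Duality gives (1.1) with $\nu=h\mu$. Lemma 3 then gives (i) and (ii).

### 3.2 The quenched invariance principle

Fix a unit vector $u$. Work under $\mathbb P^\nu$, with the filtration $\mathcal G_t$ generated by the environment and both walks up to time $t$. Put
$$b=\sum_e u\cdot(e-v)\,p_e,\qquad g=\sum_{k\ge0}Q^kb .$$
By (1.1) and interpolation, $g\in L^p(\mu)$ for every $p<\infty$. Since $h\in L^2(\mu)$, all shifts of $g$ and of $P_1g$ have all moments under $\nu$.

The process $M_t=u\cdot S_t+g(\bar\eta_t)$ is a martingale with increments $D_t+\tilde D_t$, where
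$$D_t=u\cdot(\xi_t-v)+P_1g(\theta_{\xi_t}\bar\eta_t)-g(\bar\eta_t),\qquad \tilde D_t=g(\bar\eta_{t+1})-P_1g(\theta_{X_{t+1}}\eta_t).$$
Given $\mathcal G_t$, the variables $\xi_t,\xi_t',\eta_{t+1}$ are independent. Also $D_t$ is centred given $\mathcal G_t$, and $\tilde D_t$ is centred given $\mathcal G_t,\xi_t,\xi_t'$. So $D_t$ is conditionally orthogonal to $D_t'$, $\tilde D_t$ and $\tilde D_t'$.

**Nondegeneracy.** Write $\mathbb E[D_t^2\mid\mathcal G_t]=s(\bar\eta_t)$. If $\nu(s)=0$, then $\mu$-almost surely $u\cdot e+P_1g\circ\theta_e$ has the same value for all $e\in\mathcal R$. Integrating against $\mu$ makes $u\cdot e$ constant on $\mathcal R$, contrary to (E). Hence
$$\lim_n n^{-1}\mathbb E(u\cdot S_n)^2\ge\nu(s)>0.$$

**The walks are rarely close.** Let $Z=M-M'$, $r=n^{1/4}$ and $\varphi(y)=(r^2+y^2)^{1/2}$. Then $0\le\varphi''\le1/r$ and $|\varphi'''|\le3/r^2$. Taylor's formula and $\mathbb E\varphi(Z_n)\le C\sqrt n$ give
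$$\sum_{t<n}\mathbb E[\varphi''(Z_t)s(\bar\eta_t)]\le C\sqrt n .$$
Let $k=\lceil\log^2n\rceil$. For $t\ge k$, replace $Z_t$ by $Z_{t-k}$, condition on $\mathcal G_{t-k}$ and use (1.1). This yields
$$\mathbb E[\varphi''(Z_t)s(\bar\eta_t)]\ge\nu(s)\,\mathbb E\varphi''(Z_{t-k})-Ck/r^2-Ce^{-ck}.$$
Now $\varphi''\ge c/r$ on $[-2r,2r]$, and $|Z_t|\le|Y_t|+|g(\bar\eta_t)|+|g(\bar\eta_t')|$. Since $\nu(|g|>r/2)\le C/n$, we obtain
$$\sum_{t\le n}\mathbb P(|Y_t|\le r)\le Cn^{4/5}.\tag{3.2}$$

**Distant walks decorrelate.** Let $\Gamma_y(\eta_0)=\mathrm{Cov}\big(g(\eta_1),g(\theta_y\eta_1)\mid\eta_0\big)$. The truncation $g_m=\sum_{k<m}Q^kb$ satisfies $\|g-g_m\|_2\le Ce^{-cm}$. Moreover $g_m(\eta_1)=\mathbb E[F\mid\eta_1]$, where $|F|\le Cm$ and $F$ depends on the environment at times $1,\dots,m$ in a box of side $Cm$. If $F_y$ is the translate of $F$ by $y$, then
$$\mathrm{Cov}\big(g_m(\eta_1),g_m(\theta_y\eta_1)\mid\eta_0\big)=\mathrm{Cov}(F,F_y\mid\eta_0)-\mathbb E\big[\mathrm{Cov}(F,F_y\mid\eta_1)\mid\eta_0\big].$$
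Take $m=\lfloor c|y|^{1/A}\rfloor$. By (D), $\|\Gamma_y\|_1$ decays faster than any power of $|y|$. So does $\|\Gamma_y\|_2$, because $\|\Gamma_y\|_4\le C$.

Given $\mathcal G_t,\xi_t,\xi'_t$, the mean of $\tilde D_t\tilde D_t'$ is $\Gamma_{-Y_{t+1}}(\theta_{X_{t+1}}\eta_t)$. The law of $\theta_{X_{t+1}}\eta_t$ has a density in $L^2(\mu)$ that does not depend on $t$. Therefore
$$|\mathbb E\tilde D_t\tilde D_t'|\le C\,\mathbb P(|Y_{t+1}|\le r)^{1/2}+C\sum_{|y|>r}\|\Gamma_y\|_2 .$$
Summing over $t<n$ and using (3.2) gives $\mathbb EM_nM_n'\le Cn^{9/10}$. This proves (2.1), and Theorem 2 follows from Lemma 3. ∎

## 4. Strongly Rayleigh measures

The rest of the paper proves Theorem 1. From now on $\mu$ denotes the Bernoulli$(\rho)$ product measure on the index set under discussion.

A polynomial is *stable* if it has no zero with all variables in the open upper half-plane. A law $\pi$ on $\{0,1\}^I$, with $I$ finite, is *strongly Rayleigh* (SR) if $\int\prod_xz_x^{\eta(x)}d\pi$ is stable. For countable $I$ one requires this of all finite marginals. We use three known facts.

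- **(S1)** Product measures, including point masses, are SR. The class is closed under marginals, conditioning on a coordinate, and symmetric exclusion dynamics [BBL, §§3–5].
- **(S2)** An SR measure on a finite set is a marginal of an SR measure with a deterministic number of particles [BBL, Theorem 4.2].
- **(S3)** A real, stable, multi-affine polynomial satisfies $\partial_1G\,\partial_2G\ge G\,\partial_1\partial_2G$ at every real point [Br, Theorem 5.6].

For a law $\pi$, put $\sigma_x=\eta(x)-\pi(\eta(x))$ and
$$f_x=\pi(\eta(x))-\rho,\quad V_x=\pi(\sigma_x^2),\quad a_{xy}=-\pi(\sigma_x\sigma_y)\ \ (x\ne y),\quad\zeta_{xyz}=\pi(\sigma_x\sigma_y\sigma_z).$$
The next lemma collects standard consequences of these facts.

**Lemma 4.** If $\pi$ is SR and $x,y,z$ are distinct, then
$$a_{xy}\ge0,\qquad\sum_{w\ne x}a_{xw}\le V_x,\qquad\zeta_{xyz}^2\le4a_{xy}a_{xz}a_{yz}.$$

*Proof.* Consider
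$$G(u)=\pi\Big(\prod_{i=1}^3(1+u_i\sigma_i)\Big)=1-\sum_{i<j}a_{ij}u_iu_j+\zeta_{123}u_1u_2u_3 .$$
With $m_i=\pi(\eta(i))$, this is $\prod_i(1-m_iu_i)$ times the generating polynomial evaluated at $z_i=(1+(1-m_i)u_i)/(1-m_iu_i)$. These Möbius maps preserve the upper half-plane, so $G$ is stable.

At $(0,0,w)$, (S3) reads $a_{13}a_{23}w^2-\zeta_{123}w+a_{12}\ge0$ for all real $w$. This gives the first and third claims. In the extension from (S2), the covariances of $\eta(x)$ with all sites sum to zero, and the off-diagonal ones are nonpositive. This gives the second claim. ∎

Suppose we reveal $\eta(z)$, where $V_z>0$. Put $\chi=\sigma_z/V_z$ and $\Gamma_x=\pi(\sigma_x\sigma_z)$. For any $F$ we have $\pi(F\mid\eta(z))=\pi(F)+\chi\,\pi(F\sigma_z)$. So the new means and covariances are
$$\hat f_x=f_x+\chi\Gamma_x,\qquad \hat a_{xy}=a_{xy}-\chi\zeta_{xyz}+\chi^2\Gamma_x\Gamma_y.\tag{4.1}$$
Here $\pi(\chi)=0$, $\pi(\chi^2)=1/V_z$ and $|\chi|\le1/V_z$. If $V_z=0$, nothing changes.

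With $K=4/(\rho(1-\rho))$, define
$$r_x=\sum_{y\ne x}a_{xy}^2,\qquad\psi_x=f_x^2+Kr_x,\qquad\Psi(\pi)=\sum_x\psi_x .$$

**Proposition 5.** Let $\pi$ be SR on a countable set. The following hold with $C=C(\rho)$.

(a) $\|\pi-\mu\|_{TV}\le C\,\Psi(\pi)^{1/2}$.

(b) For finite $B$, let $\pi^B$ be the conditional law of $\eta|_{B^c}$ given $\eta|_B$. Then, for every $s>0$,
$$\pi\big(\Psi(\pi^B)>s\big)\le C\Psi(\pi)+\frac Cs\sum_{x\notin B}\psi_x .$$

*Proof.* We reveal coordinates one at a time, as in localization schemes [CE].

Reveal and delete a site $z$ with $\psi_z\le\delta$, where $\delta$ is so small that $1/V_z\le K/2$. For distinct $x,y\ne z$, (4.1) and Lemma 4 give
$$\mathbb E\hat f_x^2\le f_x^2+\tfrac K2a_{xz}^2,\qquad \mathbb E\hat a_{xy}^2\le a_{xy}^2+Ca_{xy}a_{xz}a_{yz}+Ca_{xz}^2a_{yz}^2 .$$
Sum over $y$, recalling that $z$ has been deleted:
$$\mathbb E\hat r_x\le r_x-a_{xz}^2+Ca_{xz}\sqrt{r_xr_z}+Cr_xr_z\le r_x-\tfrac12a_{xz}^2+C_1r_xr_z .$$
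Consequently
$$\mathbb E\hat\psi_x\le(1+C_1\psi_z)\psi_x\qquad(x\ne z).\tag{4.2}$$

Decrease $\delta$ so that $C_1\delta\le1/2$. Reveal and delete the sites of $B$ in a fixed order. Let $\Psi_k$ be the value of $\Psi$ after $k$ steps. Let $A_k$ be the sum of $\psi_z$ over the first $k$ sites, each evaluated just before it is revealed. Let $\tau$ be the first $k$ with $\Psi_k+A_k/2>\delta$, with $\tau=\infty$ if there is none.

Before $\tau$, (4.2) bounds the conditional mean of $\Psi_{k+1}$ by
$$(1+C_1\psi_z)(\Psi_k-\psi_z)\le\Psi_k-\psi_z/2.$$
So $\Psi_k+A_k/2$, stopped at $\tau$, is a supermartingale. Hence
$$\mathbb P(\tau<\infty)\le\Psi(\pi)/\delta,\qquad\mathbb EA_{\tau\wedge|B|}\le2\Psi(\pi).$$

For (a), sample the sites of $B$ from $\pi$ until $\tau$, and as independent Bernoulli$(\rho)$ variables afterwards. The resulting law is within $\Psi(\pi)/\delta$ of the marginal of $\pi$. By the chain rule, its relative entropy with respect to $\mu$ is at most $\mathbb EA_{\tau\wedge|B|}/(\rho(1-\rho))$. Apply Pinsker's inequality and let $B$ exhaust the index set.

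For (b), (4.2) shows that $e^{-C_1A_k}$ times the current value of $\sum_{x\notin B}\psi_x$, stopped at $\tau$, is a supermartingale. On $\{\tau=\infty\}$ we have $A_{|B|}\le2\delta$, and the final sum is $\Psi(\pi^B)$. Markov's inequality finishes the proof. ∎

## 5. What an observer can learn about exclusion

From now on $\|\cdot\|_r$ is the $\ell^r$ norm. Fix $q=15/8$ and put
$$N(\pi)=\|f(\pi)\|_q+\|a(\pi)\|_q .$$
Both $N$ and $\Psi$ are shift invariant, and $N(\mu)=0$.

Let $H_t$ be the one-particle semigroup, and let $H_t^{(2)}$ be that of two labelled particles moved by the swaps. Both are symmetric Markov semigroups. The kernel of $H_t$ is at most $C(1+t)^{-d/2}$. By negative correlation for exclusion started from two particles, the kernel of $H_t^{(2)}$ is at most $C(1+t)^{-d}$. Interpolation gives, for $d\ge3$,
$$\|H_t\|_{1\to q}^q+\|H_t\|_{1\to2}^2+\|H^{(2)}_t\|_{4/3\to q}^q+\|H^{(2)}_t\|_{1\to q}\le C(1+t)^{-6/5}.\tag{5.1}$$
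For $d=3$ the four exponents are $21/16$, $3/2$, $39/32$ and $7/5$.

Put $\mathcal D(f)_{xy}=\gamma1_{x\sim y}(f_x-f_y)^2$, so that $\|\mathcal D(f)\|_1\le C\|f\|_2^2$. Under exclusion, one-point functions evolve by $H_t$ and two-point functions by $H^{(2)}_t$. Subtracting the latter from the product of the former gives
$$f(\pi P_T)=H_Tf,\qquad a(\pi P_T)=H_T^{(2)}a+\int_0^TH^{(2)}_{T-u}\mathcal D(H_uf)\,du .\tag{5.2}$$
We have $\|H_uf\|_2\le\|f\|_q$, and the $\ell^q\to\ell^2$ norms of both semigroups tend to zero. So (5.1) and (5.2) imply
$$N(\pi P_T)\le N(\pi)+CN(\pi)^2\quad\text{for all }T,\tag{5.3}$$
$$\lim_{R\to\infty}\ \sup_{N(\pi)\le M}\Psi(\pi P_R)=0\quad\text{for every }M.\tag{5.4}$$

An *observer* has deterministic query times $0\le t_1\le\dots\le t_k\le T$. At time $t_i$ it may choose a site $z_i$ and learn $\eta_{t_i}(z_i)$. Its choice may depend on earlier answers and on auxiliary randomness independent of the environment.

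Its *posterior* $\pi_T$ is the law of $\eta_T$ given the answers and the auxiliary randomness. The posterior is obtained by alternating exclusion dynamics with conditioning on single sites. By (S1), it is SR whenever the initial law is.

**Proposition 6.** Let $\eta_0$ have an SR law $\pi$, and put $W=\sum_i(1+T-t_i)^{-6/5}$. For every observer,
$$N(\pi_T)\le2N(\pi P_T)+Z,\qquad\|Z\|_{L^p}\le C_p(W^{1/q}+W)\quad\text{for all }p<\infty.$$

*Proof.* Consider a query at $z$. Lemma 4 gives $\|\Gamma\|_1\le2V_z$. Summing over distinct $x,y\ne z$, Lemma 4 and Hölder's inequality give
$$\sum|\zeta_{xyz}|^{4/3}\le2^{4/3}\Big(\sum a_{xy}a_{xz}\Big)^{1/3}\Big(\sum a_{xy}a_{yz}\Big)^{1/3}\Big(\sum a_{xz}a_{yz}\Big)^{1/3}\le V_z^{4/3}.$$
Indeed, the first two sums on the right are at most $V_z/4$, and the third is at most $V_z^2$. The remaining entries are $\zeta_{xzz}=\zeta_{zxz}=(1-2\pi(\eta(z)))\Gamma_x$.

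Write $\zeta_i$ for the array $(\zeta_{xyz_i})_{x\ne y}$ at the $i$-th query. The terms of (4.1) therefore obey the deterministic bounds
$$\|\chi_i\Gamma_i\|_1\le2,\qquad\|\chi_i\zeta_i\|_{4/3}\le3,\qquad\|\chi_i^2\Gamma_i\otimes\Gamma_i\|_1\le4 .$$
The first two terms are martingale differences.

Let $f,a$ refer to the initial law, and put $M_u=\sum_{t_i\le u}H_{u-t_i}(\chi_i\Gamma_i)$. By (4.1) and (5.2), $f(\pi_u)=H_uf+M_u$ and
$$a(\pi_T)=H_T^{(2)}a+\int_0^TH^{(2)}_{T-u}\mathcal D(H_uf+M_u)\,du+\sum_iH^{(2)}_{T-t_i}\big(\chi_i^2\Gamma_i\otimes\Gamma_i-\chi_i\zeta_i\big).$$
The sum of the first two terms lies pointwise between $0$ and $2a(\pi P_T)+2\int_0^TH^{(2)}_{T-u}\mathcal D(M_u)\,du$. So we may take
$$Z=\|M_T\|_q+\Big\|\sum_iH^{(2)}_{T-t_i}(\chi_i\zeta_i)\Big\|_q+CW+C\int_0^T(1+T-u)^{-6/5}\|M_u\|_2^2\,du .$$

For $1<r\le2$, the norm of an $\ell^r$-valued martingale whose increments have norms at most $b_i$ is at most $C_p(\sum b_i^r)^{1/r}$ in $L^p$ [Pi]. With (5.1), this bounds the first two terms of $Z$ by $C_pW^{1/q}$ in $L^p$. It also gives
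$$\big\|\,\|M_u\|_2^2\,\big\|_{L^p}\le C_p\sum_{t_i\le u}(1+u-t_i)^{-6/5}.$$
The convolution of $(1+t)^{-6/5}$ with itself is at most $C(1+t)^{-6/5}$. So the last term of $Z$ is at most $C_pW$ in $L^p$. ∎

## 6. Mixing of the environment seen from the walker

Generate $\xi_t$ from $\bar\eta_t|_\Lambda$ and an independent uniform variable $U_t$. By (E), we can do this so that each $e\in\mathcal R$ has an interval $I_e$ of length $\kappa$ on which $\xi_t=e$ regardless of the environment. When $U_t\in I_e$, we say that the step is *forced* to be $e$.

**Proposition 7.** There are a $Q$-invariant law $\nu\ll\mu$ and $\varepsilon\in(0,1/2)$ such that
$$\|\pi Q^k-\nu\|_{TV}\le Ck^{-\varepsilon}$$
for every $k\geq1$ and every SR law $\pi$ with $N(\pi P_{k^{19/20}})\le1$.

*Proof.* We first compare two such laws $\pi^1,\pi^2$. We may assume that $k$ is large. Put $n=\lceil k^{19/20}\rceil$. By (5.3), $N(\pi^iP_T)\le C_0$ for all $T\ge n$. In this proof posteriors are shifted so that the walker is at the origin.

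**Rounds.** Run one environment and one walker from each $\pi^i$, in rounds of length $2n$. Fix $e\in\mathcal R$ and a constant $R$, to be chosen. Each copy has an observer, who queries $X_t+\Lambda$ at each integer time, with one exception: if the last $R$ steps of a round are all forced to be $e$, it makes no queries for those steps. At the end of each round it may make up to $n$ extra queries.

Call a copy *ready* at the start $s$ of a round if $N(\pi_sP_n)\le2C_0+1$. For the queries up to time $s$, evaluated at $T=s+n$, we have $W\le Cn^{-1/5}$. By Proposition 6, each copy is ready except with probability $C/n$, however the extra queries are chosen.

Suppose that a copy is ready. Apply (5.3) and Proposition 6 from time $s$. With conditional probability at least $1/2$, the posterior just before the last $R$ steps has $N\le M$. The constant $M$ depends neither on $n$ nor on $R\le n$.

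Run the two copies independently within the round. If both are ready, then with probability at least $\kappa^{2R}/4$ both have $N\le M$ and both end with $R$ forced steps. In that case (5.3) and (5.4) show that both posteriors at the end of the round satisfy
$$N\le C,\qquad\Psi\le\delta_R,\qquad\text{where }\delta_R\to0\text{ as }R\to\infty .$$

**Extra queries.** These are made only in the case just described. Let $B$ be the set of sites $x$ such that, in at least one copy, $|f_x|>n^{-1/2}$ or $a_{xy}>n^{-1/2}$ for some $y$. The $\ell^q$ bound gives
$$|B|\le Cn^{15/16}\le n,\qquad\sum_{x\notin B}\psi_x\le Cn^{-1/16}\quad\text{in both copies}.$$
Query $B$ in both copies, coupling the two answer vectors maximally. By Proposition 5, except with probability $C\delta_R^{1/2}+Cn^{-1/32}$, the answers agree and both conditional laws on $B^c$ have $\Psi\le n^{-1/32}$. The two posteriors are then within $Cn^{-1/64}$ in total variation, and we call the round *successful*. Fix $R$ so that the exceptional probability is at most $1/2$ for large $n$.

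**Conclusion.** Each copy is still run by an observer in the sense of Section 5, because the other copy can be simulated from its answers and auxiliary randomness. With $J=\lfloor k/2n\rfloor$, the probability that none of the first $J$ rounds is successful is at most $(1-\kappa^{2R}/8)^J+CJ/n$.

At every stage, given the joint past, each copy's answer vector has the law prescribed by its own posterior. So $\pi^i_sQ^{k-s}$, sampled at the ends of rounds, is a martingale in the joint filtration. Stopping at the first successful round, or at round $J$, gives
$$\|\pi^1Q^k-\pi^2Q^k\|_{TV}\le Ck^{-\varepsilon}.\tag{6.1}$$

Finally, $\mu Q^t$ is the mean posterior of an observer who follows the walk started from $\mu$. By Proposition 6, this posterior satisfies the hypothesis of (6.1) except with probability $C/k$. Hence
$$\sup_t\|\mu Q^{t+k}-\mu Q^k\|_{TV}\le Ck^{-\varepsilon}.$$
So $\mu Q^k$ converges in total variation to an invariant law $\nu$. We have $\nu\ll\mu$ because each $\mu Q^k\ll\mu$. Now apply (6.1) with $\pi^2=\mu$. ∎

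With Lemma 3, this proves (i), (ii) and the rate in Theorem 1. It remains to prove (2.1) and that $\Sigma$ is positive definite.

## 7. Diffusive estimates

The rate in Proposition 7 is not summable. It suffices because it holds conditionally on the past, outside an event of superpolynomially small probability.

A *regular pair* is a system constructed as follows.

1. Start from an SR law $\pi$ with $N(\pi P_T)\le1/10$ for all $T\ge t_0$, where $t_0\geq0$ is an integer.
2. Before time $t_0$, run any observer that makes at most $2|\Lambda|$ queries at each integer time.
3. At time $t_0$, start two walks with fresh independent uniform variables, from sites chosen by the observer. From then on query $X_t+\Lambda$ and $X_t'+\Lambda$.

Relabel $t_0$ as time $0$. Let $\mathcal F_t$ be generated by the answers and auxiliary randomness used before the queries at time $t$. It determines $X_t$ and $X'_t$. Let $\mathbb E_t,\mathbb P_t$ denote conditioning on $\mathcal F_t$, and let $\pi_t$ be the corresponding posterior. By Proposition 6,
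$$\mathbb P\big(N(\pi_tP_n)>1/4\big)\le C_pn^{-p}\qquad(t\ge0,\ n\ge1,\ p<\infty).\tag{7.1}$$

We write $\mathcal O(b)$ for a random variable whose $L^p$ norm is at most $C_pb$ for every $p<\infty$, uniformly over times and regular pairs.

Let $G$ be a bounded function of $(\xi_{t+k},\xi_{t+k+1},\dots)$. Let $\bar G$ be the same function of $(\xi_0,\xi_1,\dots)$ under $\mathbb P^\nu$. Then, for $p\ge2$,
$$\|\mathbb E_tG-\mathbb E^\nu\bar G\|_{L^p}\le Ck^{-\varepsilon/2}\big(\|G\|_{L^p}+\|\bar G\|_{L^p}\big)+C_pk^{-100}\sup|G|.\tag{7.2}$$
This follows from (7.1), Proposition 7, and Hölder's inequality in the form
$$|\alpha(G)-\beta(G)|^p\le(2\|\alpha-\beta\|_{TV})^{p-1}\big(\alpha(|G|^p)+\beta(|G|^p)\big).$$

**Lemma 8.** After decreasing $\varepsilon$, the following hold for powers of two $k\le n$.

(a) $S_{t,n}=\mathcal O(n^{1/2})$ and $\mathbb E_tS_{t,n}=\mathcal O(n^{1/2-\varepsilon})$. The first bound holds for all $n$.

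(b) $\mathbb E_t[S_{t,n}\otimes S_{t,n}]=n\Sigma+\mathcal O(n^{1-\varepsilon})$, where $\Sigma=\lim n^{-1}\mathbb E^\nu[S_n\otimes S_n]$ along powers of two.

(c) $\Sigma$ is positive definite.

(d) For some constant $C_2$,
$$\big|\mathbb E_t[S_{t,n}\otimes S'_{t,n}]\big|\le\mathcal O(nk^{-\varepsilon})+\sum_{0\le i<n/k}\mathbb P_t\big(|Y_{t+ik}|\le C_2k\big)^{1/2}\,\mathcal O(k).$$

*Proof.* The exponent $\varepsilon$ may decrease from line to line, but never depends on $p$. Sums over $j$ run over powers of two.

**(a)** Fix $p\ge2$. Let $s(n)$ and $b(n)$ be the suprema of $\|S_{t,n}\|_{L^p}$ and $\|\mathbb E_tS_{t,n}\|_{L^p}$ over $t$ and regular pairs. The pair started from $\mu$ is regular and $\mu Q^t\to\nu$. So $s(n)$ also bounds the norm of $S_n$ under $\mathbb P^\nu$. Since $S_{t,n}=S_{t,1}+\sum_{j<n}S_{t+j,j}$, (7.2) gives
$$b(n)\le C+C\sum_{j<n}j^{-\varepsilon}s(j).$$

We use a dyadic martingale decomposition, as in [PUW]. Put $A_k=\sum_{0\le i<n/k}\mathbb E_{t+ik}S_{t+ik,k}$. Then:

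- $S_{t,n}-A_1$ is a sum of $n$ bounded martingale differences;
- $A_k-A_{2k}$ is a sum of $n/2k$ martingale differences of $L^p$ norm at most $2b(k)$;
- $A_n=\mathbb E_tS_{t,n}$.

Burkholder's inequality gives
$$\|A_k\|_{L^p}\le C\sqrt n\sum_{k\le j\le n}\frac{b(j)}{\sqrt j},\qquad s(n)\le C\sqrt n\Big(1+\sum_{j\le n}\frac{b(j)}{\sqrt j}\Big).$$
Thus $s(n)\le Cn^\alpha$ with $\alpha\ge1/2$ implies $b(n)\le Cn^{\alpha-\varepsilon}$, and then $s(n)\le Cn^{\max(1/2,\alpha-\varepsilon/2)}$. Starting from $\alpha=1$, finitely many iterations prove (a) for powers of two. Binary expansion extends the first bound to all $n$. We also obtain
$$A_k=\mathcal O(n^{1/2}k^{-\varepsilon}).\tag{7.3}$$

**(b)** Let $\Sigma_n=\mathbb E^\nu[S_n\otimes S_n]$. Apply (a) to the pair started from $\mu$ and let $t\to\infty$. This gives $|\Sigma_{2n}-2\Sigma_n|\le Cn^{1-\varepsilon}$, so $\Sigma_n=n\Sigma+O(n^{1-\varepsilon})$. With $l=\lceil n^{1/4}\rceil$ we have $|S_{t,n}-S_{t+l,n}|\le Cl$. Now apply (7.2) to $S_{t+l,n}\otimes S_{t+l,n}$.

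**(c)** Suppose that $u\cdot\Sigma u=0$ with $u\ne0$. Let $w(n)=\|u\cdot S_n\|_{L^2(\mathbb P^\nu)}$. We first show that $w$ is bounded on powers of two.

Split two adjacent intervals of length $n$ into blocks of lengths $1,1,2,4,\dots$, moving away from their common endpoint. Apply (7.2) with $p=2$, starting from $\mu$ and letting $t\to\infty$. Blocks of lengths $j,j'$ on opposite sides then have stationary covariance at most $C(jj')^{-\varepsilon}(1+w(j))(1+w(j'))$ in absolute value. So
$$|w(2n)^2-2w(n)^2|\le C\Big(\sum_{j\le n}j^{-\varepsilon}(1+w(j))\Big)^2 .$$
Since $w(n)^2/n\to0$ along powers of two, we also have
$$w(n)^2\le\sum_{i\ge0}2^{-i-1}\big|w(2^{i+1}n)^2-2w(2^in)^2\big| .$$
Hence a bound $w(n)\le Cn^\alpha$, with $0\le\alpha\le1/2$, improves to $w(n)\le Cn^{\max(0,\alpha-\varepsilon/2)}$. Iterating shows that $w$ is bounded on powers of two.

By stationarity, $w(l)\le C$ whenever $l$ is a sum or difference of two powers of two. Since $\mu\ll\nu$, there is $L$ such that, for all these $l$, the event $\{|u\cdot S_l|>L\}$ has probability at most $1/10$ under both $\mathbb P^\nu$ and $\mathbb P^\mu$.

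By (E), there is $e\in\mathcal R$ with $u\cdot(e-v)\ne0$. Choose a power of two $R$ with
$$R\,|u\cdot(e-v)|>3L,\qquad \|\nu P_R-\mu\|_{TV}\le1/10.$$
The second condition can be met because $\nu\ll\mu$ and $\mu$ is reversible and ergodic.

For powers of two $R\le t<n$, let $B_t$ be the event that steps $t,\dots,t+R-1$ are forced to be $e$. Let $F=\{|u\cdot S_{n+R}|>L\}$. Under $\mathbb P^\nu(\cdot\mid B_t)$, the law of $S_t$ is unchanged, and the law of $\bar\eta_{t+R}$ is a shift of $\nu P_R$. Therefore
$$\mathbb P^\nu(F\mid B_t)\ge7/10,\qquad\text{whereas}\qquad\mathbb P^\nu(F)\le1/10 .$$
The events $B_t$ are independent and each has probability $\kappa^R$. Their number tends to infinity with $n$. This contradicts Bessel's inequality $\sum_t\mathrm{Cov}(1_F,1_{B_t})^2/\mathrm{Var}(1_{B_t})\le1$.

**(d)** We first show that
$$1\{|Y_t|>C_2k\}\;\mathbb E_t[S_{t,k}\otimes S'_{t,k}]=\mathcal O(k^{1-\varepsilon}).\tag{7.4}$$

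Construct the exclusion process after time $t$ from Poisson swap clocks on the edges. The value $\eta_s(x)$ is found by tracing the swaps back to time $t$ and reading one coordinate of $\eta_t$. For large $C_2$, except with probability $Ce^{-ck}$, all traces from the space-time points that $X$ can inspect during $[t,t+k]$ stay within $C_2k/3$ of $X_t$. The same holds for $X'$.

On $\{|Y_t|>C_2k\}$, the two walks then use disjoint sets of clocks. Up to an error $Ck^2e^{-ck}$, we may therefore give the walks the same $\eta_t$ but independent clocks. This does not change the law of either walk given $\mathcal F_t$.

In the new system, given the clocks and uniform variables of $X$, its next $k$ steps are determined by $|\Lambda|k$ adaptive queries to $\eta_t$. Enlarge $\mathcal F_t$ by all this information to get $\tilde{\mathcal F}$, and let $\tilde\pi$ be the resulting posterior for $\eta_t$.

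Put $l=\lceil k^{19/20}\rceil$ and $T=l^{19/20}$. These queries have $W\le|\Lambda|kT^{-6/5}\le Ck^{-0.08}$. By (7.1) and Proposition 6, $N(\tilde\pi P_T)\le1$ except with probability $C_pk^{-p}$. So (7.2) holds for $X'$, conditionally on $\tilde{\mathcal F}$, with gap $l$. It gives
$$\mathbb E[S'_{t,k}\mid\tilde{\mathcal F}]=\mathcal O\big(l^{1/2}+l^{-\varepsilon}k^{1/2}\big).$$
Since $S_{t,k}=\mathcal O(k^{1/2})$ is $\tilde{\mathcal F}$-measurable, (7.4) follows.

Now write $S_{t,n}=A_k+\sum_iD_i$, where $D_i=S_{t+ik,k}-\mathbb E_{t+ik}S_{t+ik,k}$, and do the same for $S'$. By (7.3), the terms containing $A_k$ or $A_k'$ contribute $\mathcal O(nk^{-\varepsilon})$. For $i\ne i'$ we have $\mathbb E_t[D_i\otimes D'_{i'}]=0$. By (a) and (7.4),
$$\mathbb E_{t+ik}[D_i\otimes D_i']=\mathcal O(k^{1-\varepsilon})+1\{|Y_{t+ik}|\le C_2k\}\,\mathcal O(k).$$
The conditional Cauchy–Schwarz inequality completes the proof. ∎

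## 8. Two walks separate

Fix $\varepsilon$ as in Lemma 8. In this section we use Euclidean coordinates in which $\Sigma$ is the identity. Put $\varphi(y)=\min(1,|y|^{-1/2})$. For $|y|>1$,
$$\Delta\varphi(y)=-\tfrac12\big(d-\tfrac52\big)|y|^{-5/2}<0 .$$

### 8.1 A drift inequality

For a power of two $\ell$, let $m_\ell$ be the largest power of two not exceeding $\ell^{2-\varepsilon}$. Call $(t,\ell)$ *bad* if one of the following occurs.

- **(B1)** $\max_{s\le m_\ell}|Y_{t+s}-Y_t|>\ell/2$.
- **(B2)** $\ell\le|Y_t|<2\ell$ and $\mathbb E_t\varphi(Y_{t+m_\ell})>\varphi(Y_t)-c_0m_\ell\ell^{-5/2}$.

We claim that, for small enough $c_0>0$ and every regular pair,
$$\mathbb P\big((t,\ell)\text{ is bad}\big)\le C_p\ell^{-p}\quad\text{for all }p.\tag{8.1}$$

For (B1) this follows from Lemma 8(a) and a union bound.

For (B2), write $m=m_\ell$ and work on $\{\ell\le|Y_t|<2\ell\}$. Apply Lemma 8(d) with $k\asymp\sqrt\ell$. For large $\ell$, each event appearing there implies (B1). Combining this with Lemma 8(b),
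$$\mathbb E_t\big[(Y_{t+m}-Y_t)^{\otimes2}\big]=2mI+\mathcal O(m\ell^{-\varepsilon/2}).$$
Expand $\varphi$ to second order outside the event (B1), whose own contribution is negligible. This gives
$$\mathbb E_t\varphi(Y_{t+m})-\varphi(Y_t)=m\Delta\varphi(Y_t)+\mathcal O\big(\ell^{-3/2}m^{1/2-\varepsilon}+m\ell^{-5/2-\varepsilon/2}+\ell^{-7/2}m^{3/2}\big).$$
Since $m\asymp\ell^{2-\varepsilon}$, the error is $\mathcal O(m\ell^{-5/2-\varepsilon/2})$. Markov's inequality gives (8.1).

### 8.2 One attempt to escape

Let $L$ be large and put $b(t)=\max(L,t^{1/20})$. Consider a regular pair with $|Y_0|\ge L^2$. Set $s_0=0$ and $s_{j+1}=s_j+m_{\ell_j}$, where $\ell_j$ is the power of two with $\ell_j\le|Y_{s_j}|<2\ell_j$.

The attempt *fails* at the first time $s_j$ at which one of the following holds:

- $|Y_{s_j}|<b(s_j)$;
- (B2) holds for $(s_j,\ell_j)$;
- (B1) holds for $(s_{j-1},\ell_{j-1})$.

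Call this stopping time $\tau$. On $\{\tau=\infty\}$, for $t\in[s_j,s_{j+1}]$ we have $|Y_t|\ge\ell_j/2$ and $t\le2(2\ell_j)^{20}$. Thus
$$\tau=\infty\quad\Longrightarrow\quad|Y_t|\ge ct^{1/20}\ \text{ for all }t.\tag{8.2}$$

**Lemma 9.** For all $T\ge0$, $\ \mathbb P(T\le\tau<\infty)\le Cb(T)^{-1/2}$, with $C$ independent of $L$.

*Proof.* Suppose the failure occurs at a time $\tau\ge T$ and $|Y_\tau|\ge b(\tau)$. It is then caused by a bad pair $(s,\ell)$ with $2\ell>b(s)$ and $s+\ell^2\ge T$. These conditions imply $\ell\ge cb(T)$ and $s\le(2\ell)^{20}$. By (8.1) and a union bound, this has probability at most $C/b(T)$.

For the remaining failures, use the process
$$\varphi(Y_{s_j})+c_0\sum_{i<j}m_{\ell_i}\ell_i^{-5/2}.$$
Stopped at $\tau$, it is a nonnegative supermartingale with initial value at most $1/L$. So the event $\{\tau\le L^{20},\ |Y_\tau|<L\}$ has probability at most $L^{-1/2}$. This event matters only if $T\le L^{20}$, in which case $b(T)=L$.

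Next let $U\ge\max(T,L^{20})$, and suppose that $\tau\in[U,2U)$ and $|Y_\tau|<b(\tau)$. There are two cases.

- If $\ell_j\le U^{1/5}$ for all $s_j<\tau$, the supermartingale reaches $c_0U^{1/2}$. This has probability at most $CU^{-1/2}$.
- Otherwise the stopped supermartingale $\varphi(Y_{s_j})$ rises from below $U^{-1/10}$ to above $(2U)^{-1/40}$. This has probability at most $CU^{-3/40}$.

Summing over $U=2^i\max(T,L^{20})$ proves the lemma. ∎

Fix $L$ so large that $\mathbb P(\tau<\infty)\le1/2$.

### 8.3 Completion of the proof of Theorem 1

Start the environment from $\mu$ and run one walk up to time $t_0$. Then start two walks from its position, and relabel $t_0$ as $0$. This is a regular pair. All estimates below are uniform in $t_0$.

Fix distinct $e,e'\in\mathcal R$ and an integer $R$ with $R|e-e'|\ge L^2$. For large $n$, divide time into cycles $[s,s+2n]$. Since $N(\mu P_T)=0$, Proposition 6 and (5.3) show that, except with probability $C/n$,
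$$N(\pi_sP_T)\le1/10\quad\text{for all }T\ge n.\tag{8.3}$$

At time $s+n-R$, one of the two vectors $Y_{s+n-R}\pm R(e-e')$ has norm at least $L^2$. Select the corresponding assignment of $e,e'$ to the two walks. Consider the event that their next $R$ steps are all forced accordingly. It has probability $\kappa^{2R}$ given $\mathcal F_{s+n-R}$ and the whole environment. So conditioning on it merely prescribes these steps.

Given this event and $\mathcal F_s$, and on (8.3), the walks from time $s+n$ onward therefore form a regular pair at distance at least $L^2$. In that case we start an attempt at time $s+n$.

Call the cycle *successful* if an attempt is started and has not failed by time $s+2n$. On (8.3), this has conditional probability at least $\kappa^{2R}/2$ given $\mathcal F_s$. By Lemma 9, the probability that the cycle is successful but its attempt fails later is at most $Cn^{-1/40}$.

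Take $J=\lceil\log^2n\rceil$ cycles. Except with probability
$$(1-\kappa^{2R}/2)^J+CJn^{-1/40}\le Cn^{-1/50},$$
some attempt started before time $2nJ$ never fails. Choosing $n=\lfloor\sqrt t\rfloor$ and using (8.2), we get
$$\mathbb P\big(|Y_t|\le ct^{1/20}\big)\le Ct^{-1/100}.\tag{8.4}$$

Finally let $n$ be a large power of two. Apply Lemma 8(d) at time $0$ with $k\asymp n^{1/50}$, and take expectations. The blocks starting before time $\sqrt n$ contribute at most $C\sqrt n$, and (8.4) applies to all the others. Hence
$$\big|\mathbb E[S_n\otimes S_n']\big|\le C\big(n^{1-\varepsilon/50}+n^{1/2}+n^{1-1/400}\big).$$
The environment seen from the common starting point has law $\mu Q^{t_0}$, which tends to $\nu$ in total variation. Letting $t_0\to\infty$ proves (2.1). Lemma 3 and Lemma 8(c) now give (iii). ∎
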